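\documentclass[11pt]{amsart}
\usepackage{amssymb,hyperref}

\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\NN}{\mathbb N}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\coker}{coker}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{prop}[Theorem]{Proposition}
\newtheorem{lemm}[Theorem]{Lemma}
\newtheorem{Fact}[Theorem]{Fact}
\theoremstyle{remark}
\newtheorem{rem}[Theorem]{Remark}
\newtheorem{conv}[Theorem]{Convention}

\begin{document}

\title{Exponentially many rational curves on K3 surfaces}
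\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the number $S_d$ of rational curves of degree at most $d$ grows exponentially on every polarized K3 surface in characteristic zero: $(\log S_d)/d$ converges to some $\tau>0$.
If the surface has degree $2h$, then $S_d$ is bounded by an explicit function of $d/\sqrt h$, and $\tau\leq 2\pi/\sqrt h$.
This bound is asymptotically attained, as $h\to\infty$, by all K3 surfaces of Picard number one.
We also show that no algebraic differential equation is satisfied by all rational curves on a K3 surface.
\end{abstract}

\maketitle

\section{Introduction}

By a theorem of Bogomolov and Mumford, there is a rational curve on each complex projective K3 surface \cite{MM}.
There are in fact infinitely many. This was established for very general surfaces in \cite{Chen}, for large classes of special ones in \cite{BT}, \cite{BHT}, \cite{LL}, and finally for all of them by Chen, Gounelas and Liedtke \cite{CGL}.

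The next question is how many there are in a given degree.
Let $(X,H)$ be a polarized K3 surface of degree $H^2=2h$, and put
\[
S_d := \#\{\text{rational curves } C\subset X \text{ with } \deg(C)=C.H\leq d\}.
\]
This number is well understood when $d$ is small compared with $\sqrt h$.
Miyaoka bounded a weighted version of it for $h>2d^2$ \cite{Miyaoka}, and Rams and Sch\"utt proved the sharp bound $S_d\leq 24$ for $h>42d^2$ \cite{RS}.
For large $d$, one has $S_d\to\infty$ by \cite{CGL}. To our knowledge, the order of growth has not been determined for any K3 surface.

A prediction comes from the Yau--Zaslow numbers $n_g$, which satisfy
\begin{equation}\label{eq:ng}
\sum_{g\geq0}n_gq^g=\prod_{m\geq1}(1-q^m)^{-24},\qquad
\log n_g=4\pi\sqrt g-\tfrac{27}4\log g+O(1).
\end{equation}
They count rational curves of arithmetic genus $g$ in a linear system whose members are all integral \cite{YZ}, \cite{Beauville}, \cite{BL}.
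Since a curve of degree $d$ has $g\leq d^2/4h+1$, they suggest that $S_d$ might be as large as $e^{2\pi d/\sqrt h}$.
However, on a fixed surface all linear systems of large degree and genus have reducible members, and curves are counted with multiplicities which may be exponentially large.
Thus \eqref{eq:ng} by itself gives no lower bound for $S_d$.
Our main result determines the order of growth on every K3 surface.

\begin{Theorem}\label{thm}
Let $(X,H)$ be a polarized K3 surface of degree $2h$ over an algebraically closed field of characteristic zero.
\begin{enumerate}
\item[(i)] The limit
\[
\tau=\tau(X,H):=\lim_{d\to\infty}\frac{\log S_d}{d}
\]
exists and is positive.
\item[(ii)] For all $d\in\NN$, writing $t=d/\sqrt h$, one has
\[
S_d\leq 25\,(t^2+5)^{20}\,e^{2\pi t}.
\]
In particular, $\tau\leq 2\pi/\sqrt h$.
\item[(iii)] There is an absolute constant $h_0$ such that, if $\Pic(X)=\ZZ H$ and $h\geq h_0$, then
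\[
\frac{2\pi}{\sqrt h}-\frac{4\log h}{h}\;\leq\;\tau\;\leq\;\frac{2\pi}{\sqrt h}.
\]
\end{enumerate}
\end{Theorem}

The curves are counted without multiplicities, and no genericity is assumed. For instance, (iii) applies to surfaces over $\bar\QQ$.
Part (ii) shows that $S_d$ is bounded in terms of $d/\sqrt h$ alone, also beyond the range of \cite{Miyaoka}, \cite{RS}. By (iii), the constant $2\pi$ is optimal.
Part (iii) is a special case of the following bound, valid for any Picard number.

\begin{Theorem}\label{thm2}
In the situation of Theorem \ref{thm}, let $L$ be an effective class with $L^2=2g-2\geq 4692$ such that all members of $|L|$ are integral. Then
\[
\tau\geq\frac1{L.H}\log\frac{n_g}{6L^2+48}.
\]
\end{Theorem}

To remove the multiplicities from \eqref{eq:ng}, we need to control the singularities of most rational curves. This leads to a result of independent interest.
Fix algebraically independent rational functions $x,y$ on $X$. By an \emph{algebraic differential equation} for curves on $X$, we mean an equation
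$Q(dy/dx,\hdots,d^ky/dx^k)=0$, where $Q$ is a non-zero polynomial over the function field of $X$.

\begin{Theorem}\label{thm3}
Let $(X,H)$ be as in Theorem \ref{thm}.
\begin{enumerate}
\item[(i)] The number of rational curves of degree at most $d$ which satisfy a given algebraic differential equation is bounded by a polynomial in $d$. Hence no such equation holds for all rational curves on $X$.
\item[(ii)] Given $\eta>0$, the number of rational curves $C$ of degree at most $d$ with at least $\eta\deg(C)$ singular branches is bounded by a polynomial in $d$.
\end{enumerate}
\end{Theorem}

For equations of first order, the last assertion of (i) amounts to the density of rational curves in $\PP(T_X)$, which was studied in \cite{CG}, \cite{Baltes}.

Our lower bounds build on the method of Bogomolov, Hassett and Tschinkel \cite{BHT}, refined in \cite{LL}, \cite{CGL}: reduce $X$ modulo a prime where the Picard number jumps, and lift a rigid reducible curve.
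Those papers vary the prime to obtain curves of growing degree.
Here a single prime, supplied by \cite{SSTT}, \cite{Tayou}, yields exponentially many curves.
We arrange given rational curves in a long chain and close it off with curves whose classes do not lift. Every node is then smoothed in characteristic zero.
For Theorem \ref{thm2}, Demailly's jet differentials \cite{Demailly} show that suitable chains lift to curves of small multiplicity, and therefore to many different curves.

\begin{rem}
We do not determine the exact value of $\tau$ for any surface. Positive characteristic enters only as a tool; the growth of $S_d$ over $\bar{\mathbb F}_p$ remains open.
\end{rem}

\begin{conv}
Rational curves are integral, and $H$ is only required to be ample.
In characteristic zero a K3 surface is not uniruled, so $S_d$ is finite, and extending the algebraically closed ground field produces no new rational curves.
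We therefore take $X$ to be defined over $\CC$.
\end{conv}

\section{Set-up}

In this section, $Y$ is a projective K3 surface over an algebraically closed field of characteristic $p\geq0$.
We use the theorem of Bogomolov and Mumford in the following form.

\begin{Fact}[{\cite[Thm.~1.1]{LL}}]\label{fact:BM}
Each non-zero effective divisor on $Y$ is linearly equivalent to a sum of rational curves.
\end{Fact}

All stable maps will be unpointed and of genus zero.
Let $f:T\to Y$ be a stable map without automorphisms which is an isolated point of the moduli space of stable maps to $Y$.
Its \emph{multiplicity} $\mu(f)$ is the length of the local ring at this point.
For a rational curve $C$, we write $\mu(C)$ for the multiplicity of the normalization $C^\nu\to Y$.
A \emph{branch} of $C$ is a point of $C^\nu$. It is singular if $C^\nu\to Y$ is ramified there.

\begin{Fact}[\cite{Beauville}, \cite{FGS}]\label{fact:mult}
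Let $Y$ be a complex K3 surface.
\begin{enumerate}
\item[(a)] If $|L|$ consists of integral curves of arithmetic genus $g\geq1$, then the multiplicities of its rational members add up to $n_g$.
\item[(b)] Given $c$, there is $B\geq1$ with the following property. If a rational curve $C\subset Y$ has $s$ singular branches, each with $\delta$-invariant at most $c$, then $\mu(C)\leq B^s$.
\end{enumerate}
\end{Fact}

Indeed, $\mu(C)$ is the Euler number of the compactified Jacobian of $C$ by \cite{FGS}.
By \cite{Beauville}, these Euler numbers satisfy (a), and they are products of local factors, one for each singular branch.
The factor of a branch with invariant $\delta$ is the Euler number of a variety of $\delta$-dimensional subspaces of $\CC[z]/(z^{2\delta})$ which are stable under two operators. For $\delta\leq c$ these varieties form a bounded family, whence (b).

Let $\Def(Y)$ denote the Kuranishi space over $\CC$, and the formal deformation space over the Witt vectors if $p>0$.
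The next lemma is a standard strengthening of the dimension estimate used in \cite{BHT}, \cite{LL}.

\begin{lemm}\label{lem:def}
Let $f$ be as above, with class $L=f_*[T]$. Assume that $c_1(L)\neq0$ in $H^1(Y,\Omega_Y^1)$.
Then the deformation space of $(Y,f)$ is finite and flat of degree $\mu(f)$ over the locus $\Def(Y,L)$ where $L$ deforms.
\end{lemm}

\begin{proof}
The locus $\Def(Y,L)$ is given by one equation \cite{Deligne}. Its linear term is the cup product with $c_1(L)$, so $\Def(Y,L)$ is a smooth divisor.
Stable maps of genus zero to a K3 surface have expected dimension $-1$. Hence $\Def(Y,f)$ is cut out by $a+1$ equations in a space which is smooth of some relative dimension $a$ over $\Def(Y)$.
The determinant of $f_*\cO_T$ deforms $L$, so $\Def(Y,f)$ maps to $\Def(Y,L)$. This map is finite because $f$ is isolated.
Comparing dimensions, $\Def(Y,f)$ is a complete intersection of the same dimension as $\Def(Y,L)$. A finite map from a Cohen--Macaulay scheme to a regular one of the same dimension is flat.
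\end{proof}

If $f$ contracts no component, we define its \emph{defect} at $z\in T$ as
\[
\delta_f(z)=\dim\coker\big(\hat\cO_{Y,f(z)}\to\hat\cO_{T,z}\big).
\]
For a normalization, this is the $\delta$-invariant of the branch $z$.
A multiple cover $\PP^1\to\PP^1\to Y$ has infinite defect at its ramification points.

The defect can only go up under specialization.
To see this, take a family over a complete discrete valuation ring and form the corresponding cokernel for the total spaces at $z$.
If $\delta_f(z)<\infty$, this module is generated by $\delta_f(z)$ elements over the base. Its rank bounds the defect at each point of the geometric generic fibre which specializes to $z$.

\section{Preparations}

\subsection{Chains}
To a finite set $\cC$ of rational curves on $Y$, we attach a finite bipartite graph $\cG(\cC)$.
Its vertices are the curves in $\cC$ and the points of $Y$ through which at least two of their branches pass. Its edges are the branches through these points.

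A path is \emph{reduced} if it never runs along an edge and immediately back.
Each homotopy class of paths contains exactly one reduced path, and we identify the elements of a fundamental group with reduced loops.
If a path $\gamma$ visits the curves $C_1,\hdots,C_n$, listed with repetitions, we put
\[
\deg(\gamma)=\sum_i\deg(C_i),\qquad \mu(\gamma)=\prod_i\mu(C_i)
\]
whenever the terms are defined.

Suppose that $\gamma$ is reduced, and begins and ends at curves. Gluing $C_i^\nu$ to $C_{i+1}^\nu$ at the branches used by $\gamma$ gives a stable map $f$, which we call a \emph{chain}.
Since $\gamma$ is reduced, the two nodes on an inner component are distinct, and the two branches at a node are distinct.
Consequently $f$ has no automorphisms, and it determines $\gamma$ up to reversal.
All its defects are finite. They are at most $p_a(C_i)$, except at nodes with $C_i\neq C_{i+1}$, where they are at most
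\begin{equation}\label{eq:defect}
p_a(C_i)+p_a(C_{i+1})+C_i.C_{i+1}.
\end{equation}

\begin{lemm}\label{lem:rigid}
Let $f$ be the chain given by $\gamma$. Assume that $Y$ is not uniruled, or that all defects of $f$ are less than $(p-1)/2$.
Then $f$ is isolated, and $\mu(f)\geq\mu(\gamma)$.
\end{lemm}

\begin{proof}
Consider a deformation $\cT\to Y$ of $f$ over a smooth pointed curve $B$. We have to show that it is constant.
After a base change, the components of the generic fibre are geometrically irreducible.
Let $\cT'$ be a component of $\cT$. By semicontinuity of the defect, its general fibre maps birationally onto a rational curve $\Gamma_b$.

Suppose that $\Gamma_b$ moves. Then $Y$ is uniruled, so all branches of $\Gamma_b$ have $\delta<(p-1)/2$. We argue as in \cite{IIL}.
Let $B'$ be the smooth locus of the curve traced out by the $\Gamma_b$ in their linear system, and let $Z\subset Y\times B'$ be the total space.
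A non-zero tangent vector of $B'$ gives a non-zero section of $\cO_{\Gamma_b}(\Gamma_b)$, so $Z\to Y$ is separable.
The normalization of the generic fibre of $Z\to B'$ is a regular curve. Over the algebraic closure it becomes a unibranch partial normalization of the generic $\Gamma_b$, so all its geometric $\delta$-invariants are less than $(p-1)/2$.
A regular, geometrically integral curve with this property is smooth \cite[Thm.~5.7]{IIL}.
Thus $Y$ is separably uniruled, which is impossible since $K_Y=0$.

Hence $\Gamma_b$ is a fixed curve $C$.
The surface $\cT'$ is normal, being a family of nodal curves with smooth general fibre, so it maps to $C^\nu$.
If its special fibre had a node, both sides of the node would give the same branch of $C$. This is excluded, so $\cT'\cong C^\nu\times B$ near the base point.
Thus no node is smoothed. The nodes cannot move either, since distinct branches have isolated intersection. This proves that $f$ is isolated.

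The same applies to the normalizations of the $C_i$. Let $S$ be the product of their local deformation schemes, of length $\mu(\gamma)$.
For each node, consider the $S$-scheme of pairs of points on the two adjacent components with equal image.
Near the given pair, it is finite over $S$ and defined by two equations in a smooth scheme of relative dimension two. Hence it is flat of positive degree.
The product of these local schemes over $S$ parametrizes the deformations of $f$ which preserve all nodes. Its length is at least $\mu(\gamma)$ and at most $\mu(f)$.
\end{proof}

\subsection{Loops}\label{ss:loops}
We return to the complex surface $X$, which contains infinitely many rational curves by \cite[Thm.~A]{CGL}.
A linear relation between the classes of some of them gives a non-constant rational function $u$ whose divisor is supported on rational curves.
Fix, for the rest of the paper, a finite set $\cD$ of rational curves which contains the components of $\operatorname{div}(u)$ and those of some member of $|H|$ (Fact \ref{fact:BM}).
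As $H$ is ample, $\cG(\cC)$ is connected for every finite set $\cC\supset\cD$.
Fix a point $x_0$ which is a vertex of $\cG(\cD)$. Let $d_0$ be an upper bound for the degrees of the curves in $\cD$ and of the polar divisor of $u$.

\begin{lemm}\label{lem:two}
A rational curve $C$ of degree greater than $d_0$ has two distinct branches which pass through points on curves of $\cD$.
\end{lemm}

\begin{proof}
Otherwise $u|_{C^\nu}$ has no zero or no pole, so it is a constant $\lambda$.
Then $C$ lies in the zero divisor of $u-\lambda$, whose degree is at most $d_0$.
\end{proof}

For each such $C$, choose a loop $\ell_C$ as follows. It runs from $x_0$ through $\cD$ to the first branch, crosses $C$ to the second branch, and returns to $x_0$ through $\cD$.
Taking shortest paths, we get
\begin{equation}\label{eq:c0}
\deg(\ell_C)\leq\deg(C)+c_0,\qquad c_0=2\sum_{D\in\cD}\deg(D).
\end{equation}
We will repeatedly use the following observation.
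Take a product of loops $\ell_C$, without inverses, and of loops which avoid the curves $C$ in question.
Then no visit to any of these curves $C$ is cancelled when the product is reduced, because $C$ is always entered by its first branch and left by its second.

\section{The upper bound}

For $L\in\Pic(X)$, let $\cR_L$ be the set of rational curves in $|L|$.
We begin by showing that its elements can be chained in many ways.

\begin{lemm}\label{lem:pencil}
Assume that $L^2>0$, and let $z$ be a branch of $C\in\cR_L$.
With at most $3L^2+24$ exceptions, the curves in $\cR_L$ differ from $C$ and meet $C$ in a branch other than $z$.
\end{lemm}

\begin{proof}
If $C'\neq C$ is an exception, its equation pulls back to a section on $C^\nu$ with divisor $(L^2)z$.
Any two such sections are proportional, so all exceptions lie in one pencil through $C$.
At most $L^2$ blow-ups turn this pencil into a fibration with connected fibres, whose genus $g$ satisfies $1\leq g\leq L^2/2+1$.
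The Euler numbers of the fibres exceed that of the general fibre by a total of at most
\[
24+L^2+4(g-1)\leq 3L^2+24.
\]
No fibre contributes negatively, and one with a rational component contributes at least $1$ \cite[III.11]{BHPV}.
\end{proof}

The next bound does not require $L$ to be primitive.

\begin{prop}\label{prop:upper}
If $L^2>0$, then $\#\cR_L\leq 3L^2+24+\exp\big(2\pi\sqrt{2L^2}\big)$.
\end{prop}

\begin{proof}
Put $r=\#\cR_L$ and $q=3L^2+24$. We may assume $r>q$.
Let $L$ be a positive multiple of the primitive class $L_0$, and put $n=L_0^2$.
Noether--Lefschetz loci are dense in $\Def(X,L_0)$, while those of bounded discriminant are locally finite.
So there are surfaces $X'$ arbitrarily close to $X$ with $\Pic(X')=\ZZ L_0\oplus\ZZ v$ of arbitrarily large discriminant $-\Delta$.
By Lemma \ref{lem:def}, we may assume that $|L|$ contains at least $r$ rational curves on $X'$. In particular, $L_0$ is nef on $X'$.

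A class $D=aL_0+jv$ satisfies $nD^2=(D.L_0)^2-j^2\Delta$. Hence an integral curve in this class has $D.L_0\geq|j|\sqrt{\Delta-2n}$.
Choose $D$ with $j=1$ and $\sqrt\Delta\leq D.L_0<\sqrt\Delta+n$. It is effective by Riemann--Roch, so it is equivalent to a sum of rational curves.
For large $\Delta$, the values $|j|$ of these curves add up to less than $2$.
Thus there is a rational curve $A\subset X'$ with $j=1$, and $A.L>0$.

By Lemma \ref{lem:pencil}, there are at least $(r-q)^{k-1}$ chains on $X'$ consisting of $A$ followed by $k$ rational curves from $|L|$.
They are isolated by Lemma \ref{lem:rigid}. Their class $M=A+kL$ is primitive, with $M^2=k^2L^2+O(k)$.
For $k\gg0$, Lemma \ref{lem:def} deforms them to distinct stable maps on a nearby surface with Picard group $\ZZ M$.
There, all members of $|M|$ are integral, so Fact \ref{fact:mult} (a) gives
\[
(r-q)^{k-1}\leq n_{M^2/2+1}.
\]
Take $k$-th roots, let $k\to\infty$ and apply \eqref{eq:ng}.
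\end{proof}

\subsection*{Proof of Theorem \ref{thm} (ii)}
Consider the span in $\Pic(X)\otimes\QQ$ of the rational curves of degree at most $d$.
If it is degenerate, then it is negative semi-definite. In this case the curves are fibre components of a genus one fibration, and $S_d\leq24$ by \cite[\S5]{RS}.

Assume that the span is non-degenerate, and choose a basis consisting of at most 20 of the curves.
Write each curve as $C=aH/\sqrt{2h}+w$ with $w\perp H$. Then $0<a\leq t/\sqrt2$, and $C^2\geq-2$ gives $|w^2|\leq a^2+2$. Therefore any two of the curves satisfy
\[
C^2\leq t^2/2,\qquad -2\leq C.C'\leq t^2+2.
\]
A class is determined by its intersection numbers with the basis, so at most $(t^2+5)^{20}$ classes $L$ occur.
If $L^2\leq0$, then $\#\cR_L\leq24$. Otherwise Proposition \ref{prop:upper} gives
$\#\cR_L\leq\frac32t^2+24+e^{2\pi t}\leq25e^{2\pi t}$.
\qed

\section{Lifting chains}

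This section proves our key result, which turns loops into integral curves.

\begin{prop}\label{prop:lift}
Let $\cC\supset\cD$ be a finite set of rational curves on $X$.
There are a constant $c$ and, for each $\gamma\in\pi_1(\cG(\cC),x_0)$, a non-empty finite set $\cL(\gamma)$ of rational curves on $X$ such that:
\begin{enumerate}
\item[(a)] no curve lies in more than two of the sets $\cL(\gamma)$;
\item[(b)] $\deg(\Gamma)\leq\deg(\gamma)+c$ for all $\Gamma\in\cL(\gamma)$;
\item[(c)] $\sum_{\Gamma\in\cL(\gamma)}\mu(\Gamma)\geq\mu(\gamma)/c$;
\item[(d)] all branches of all $\Gamma\in\cL(\gamma)$ have $\delta$-invariant at most $c$.
\end{enumerate}
\end{prop}

Choose a rational curve $G\notin\cC$ of degree greater than $d_0$. Put $\cC^+=\cC\cup\{G\}$ and $\Lambda=\Pic(X)$.

\subsection{Choice of a reduction}\label{ss:red}
Spread out $X$, $\Lambda$, $u$ and the curves in $\cC^+$, together with their normalizations and the branches in $\cG(\cC^+)$, over a finitely generated subring $R\subset\CC$.
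After localizing, $R$ is regular and each geometric fibre $Y$ is a K3 surface with the following properties.
\begin{enumerate}
\item The class $H$ is ample. So is $c_1H-C$ for all $C\in\cC^+$, where $c_1$ is independent of $Y$.
\item The curves in $\cC^+$ specialize to distinct rational curves, and $\cG(\cC^+)$ embeds into the graph of their specializations. The divisor of $u$ on $Y$ is the specialization of $\operatorname{div}(u)$.
\item Each curve of degree at most $d_0$ on $Y$ has its class in $\Lambda\subset\Pic(Y)$.
\end{enumerate}
For (3), note that the relative Hilbert scheme of such curves is of finite type, and remove the images of its non-dominant components.
We use the same letters for curves on $X$ and their specializations. By (2), Lemma \ref{lem:two} also holds on $Y$.

The following theorem was proved in \cite{SSTT} under a hypothesis of good reduction, which was removed by Tayou.

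\begin{Fact}[{\cite[Thm.~1.1]{Tayou}}]
A K3 surface over a number field has infinitely many places of good reduction at which the geometric Picard number increases.
\end{Fact}

We apply it to the fibre over a closed point of $\Spec(R\otimes\QQ)$. This gives closed points $s\in\Spec R$, of arbitrarily large residue characteristic $p$, whose geometric fibres have Picard number greater than $\rho(X)$.
For such a point, choose a complete discrete valuation ring $O\supset R$ with algebraically closed residue field which dominates $R_s$.
From now on, $Y$ is the special fibre of our family over $O$.
The geometric generic fibre has Picard group $\Lambda$, and its rational curves are identified with those of $X$.

The surface $Y$ may be uniruled, in which case chains on it need not be rigid. The second part of the next lemma deals with this.

\begin{lemm}\label{lem:new}
There are rational curves $A_1,\hdots,A_n\subset Y$, $n\geq2$, not necessarily distinct, such that
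\begin{equation}\label{eq:partial}
A_1+\hdots+A_n\in\Lambda,\qquad \sum_{i\in I}A_i\notin\Lambda\;\;\text{ for all }\;\emptyset\neq I\subsetneq\{1,\hdots,n\}.
\end{equation}
If $Y$ is uniruled and $p\nmid\disc\Lambda$, they can be chosen with $\deg(A_i)$ and $p_a(A_i)$ at most $c_2\sqrt p$, where $c_2$ depends only on $(X,H)$.
\end{lemm}

\begin{proof}
Pick $0\neq v\in\Lambda^\perp\subset\Pic(Y)$, and let $m$ be the least positive integer with $2hm^2\geq|v^2|$.
The classes $mH\pm v$ are effective and lie outside $\Lambda$.
Write both as sums of rational curves, and discard the curves whose classes are in $\Lambda$.
We obtain a non-empty collection of rational curves with classes outside $\Lambda$ and sum in $\Lambda$, of total degree at most $4hm$.
Among all collections with these properties, let $A_1,\hdots,A_n$ have minimal total degree. Then \eqref{eq:partial} holds.

Moreover, $A_i-H$ is not effective. Otherwise we could replace $A_i$ by a sum of rational curves equivalent to $A_i-H$, discard those in $\Lambda$, and lower the degree.
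If $\deg(A_i)>2h$, Riemann--Roch therefore gives $(A_i-H)^2<-2$. If $\deg(A_i)\leq2h$, the Hodge index theorem gives $A_i^2\leq\deg(A_i)$. In both cases,
\[
p_a(A_i)\leq\deg(A_i)+1\leq 4hm+1.
\]

Now let $Y$ be uniruled. Then $\rho(Y)=22$ \cite[\S2]{Shioda}, and $\Pic(Y)$ has discriminant group $(\ZZ/p\ZZ)^{2\sigma}$, where $\sigma$ is the Artin invariant \cite{Artin}.
As $p\nmid\disc\Lambda$, this group is also the $p$-part of the discriminant group of $\Lambda^\perp$. Thus $2\sigma$ is at most the rank $r$ of $\Lambda^\perp$.
The index of $\Lambda\oplus\Lambda^\perp$ in $\Pic(Y)$ divides $\disc\Lambda$, so
\[
|\disc\Lambda^\perp|\leq|\disc\Lambda|\,p^{2\sigma}\leq|\disc\Lambda|\,p^r.
\]
Since $\Lambda^\perp$ is definite, Minkowski's theorem lets us take $|v^2|=O(p)$. Then $m=O(\sqrt p)$.
\end{proof}

Consider the chains on $Y$ formed from $\cC^+$ and the $A_i$ in which no two of the $A_i$ are adjacent.
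If $Y$ is uniruled, their defects are $O(\sqrt p)$ by \eqref{eq:defect}, Lemma \ref{lem:new} and the inequality $C.A_i\leq c_1\deg(A_i)$ for $C\in\cC^+$. The implied constant does not depend on $s$.
By Lemma \ref{lem:rigid}, we can therefore fix $s$ with $p$ so large that
\begin{equation}\label{eq:p}
\text{all these chains are isolated, and }\;p>\deg(G)+c_0.
\end{equation}

\subsection{Proof of Proposition \ref{prop:lift}}
By property (3), the $A_i$ have degree greater than $d_0$, so the loops $\ell_{A_i}$ are defined on $Y$.
Given $\gamma$ and $j\in\{1,2\}$, take the reduced form of
\[
\ell_{A_1}\cdot\ell_G\,\gamma\,\ell_G^{\,j}\cdot\ell_{A_2}\cdot\ell_G\,\ell_{A_3}\cdots\ell_G\,\ell_{A_n}.
\]
By \ref{ss:loops}, all visits to $G$ and to the $A_i$ survive.
Delete the part before the first of these visits and the part after the last. This leaves a chain from $A_1$ to $A_n$ in which no two of the $A_i$ are adjacent.

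Passing from $j=1$ to $j=2$ raises its degree by a positive integer not exceeding $\deg(G)+c_0$.
By \eqref{eq:p}, we can choose $j$ such that the degree is prime to $p$. Let $f_\gamma$ be the resulting chain, and $L$ its class.
Then $L\in\Lambda$ by \eqref{eq:partial}. Also $c_1(L)\neq0$ in $H^1(Y,\Omega^1_Y)$, because $L.H\not\equiv0\bmod p$.

The segment between the first two visits to $G$ determines $\gamma$. Allowing for reversal, at most two loops give isomorphic stable maps $f_\gamma$.
The reduction cancels only a bounded number of edges of $\gamma$, and the multiplicity of a curve in $\cC$ cannot drop under specialization. Hence Lemma \ref{lem:rigid} yields a constant $c$, independent of $\gamma$, with
\[
L.H\leq\deg(\gamma)+c,\qquad\mu(f_\gamma)\geq\mu(\gamma)/c.
\]
Only finitely many curves are involved, so we may also assume that all defects of all $f_\gamma$ are at most $c$.

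As $L\in\Lambda$, our family over $O$ is pulled back from $\Def(Y,L)$.
By Lemma \ref{lem:def}, the relative moduli space of stable maps is finite and flat of degree $\mu(f_\gamma)$ over $O$ locally at $f_\gamma$.
So the stable maps to the geometric generic fibre which specialize to $f_\gamma$ have total multiplicity $\mu(f_\gamma)$.

Let $f$ be one of them. We claim that its source is irreducible.
Otherwise some node of $f_\gamma$ persists and splits $f$ into two parts, both with classes in $\Lambda$.
On the other hand, the node lies between the visits to $A_i$ and $A_{i+1}$ for some $1\leq i<n$. One of the parts thus has class congruent to $A_1+\hdots+A_i$ modulo $\Lambda$, contradicting \eqref{eq:partial}.

By semicontinuity, the defects of $f$ are at most $c$. In particular $f$ is not a multiple cover. It is therefore the normalization of a rational curve satisfying (d).
Let $\cL(\gamma)$ be the set of these curves. Then (b) and (c) hold, and (a) follows because a stable map has only one specialization.
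\qed

\subsection*{Proof of Theorem \ref{thm} (i)}
Fix $d$ with $N:=S_d-S_{d_0}\geq2$. Let $\cC$ consist of all rational curves of degree at most $d$.
The $N^k$ products of $k$ loops $\ell_C$, with $d_0<\deg(C)\leq d$, are distinct in $\pi_1(\cG(\cC),x_0)$, since the sequence of the curves $C$ can be read off from the reduced form.
By \eqref{eq:c0} and Proposition \ref{prop:lift},
\[
S_{k(d+c_0)+c}\geq\tfrac12N^k\qquad\text{for all }k\in\NN.
\]
Here $c$ depends on $d$ but not on $k$. As $S_e$ is non-decreasing in $e$, we get
\[
\liminf_{e\to\infty}\frac{\log S_e}e\geq\frac{\log(S_d-S_{d_0})}{d+c_0}>0.
\]
The constants $c_0,d_0$ are independent of $d$, and $S_d\to\infty$. Taking the upper limit over $d$ shows that $\liminf\,(\log S_e)/e\geq\limsup\,(\log S_d)/d$.
So the limit exists and is positive. It is finite by part (ii).
\qed

\section{Differential equations}

Changing the functions $x,y$ transforms a differential equation into another one, up to finitely many rational curves. We may thus choose them conveniently.
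Fix a finite morphism $\varphi:X\to\PP^2$, and take affine coordinates $x,y$ on $\PP^2$ such that the centre of the projection $(x,y)\mapsto x$ lies neither on the branch curve of $\varphi$ nor on any of the countably many images of rational curves.
We abbreviate $y_j=d^jy/dx^j$.

\subsection*{Proof of Theorem \ref{thm3} (i)}
Throughout the proof we discard finitely many rational curves, including those mapping into the branch curve.
Taking a norm and clearing denominators, we may assume that $Q\in\CC[x,y,y_1,\hdots,y_k]$.
If $k=0$, only finitely many curves satisfy $Q$.
Otherwise, let $Q$ involve $y_k$. By induction on $k$ and on the degree in $y_k$, we need only count curves which satisfy $Q$ but not $Q'=\partial Q/\partial y_k$.

For such a curve $C$, the plane curve $E=\varphi(C)$ has degree $O(\deg C)$, and at most $\deg\varphi$ curves lie over $E$.
So it suffices to bound the number of curves $E$ of given degree $e$ by a polynomial in $e$.
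All implied constants below are independent of $e$.

\emph{Step 1: a family containing all $E$.}
For general $\xi\in\CC$, each $E$ has a branch $y(x)$ which is holomorphic at $\xi$ and on which $Q'$ does not vanish at $\xi$.
Let $v\in\CC^{k+1}$ be the value of $(y,y_1,\hdots,y_k)$ at $\xi$.
Differentiating $Q=0$ repeatedly expresses $y_{k+i}(\xi)$ as a polynomial in $v$ of degree $O(i)$, divided by $Q'(\xi,v)^{2i-1}$.
These formulas define a power series $y_v(x)$ for every $v$ with $Q'(\xi,v)\neq0$.

Consider the following linear conditions on polynomials $g(x,y)$ of degree at most $e$:
\[
g(x,y_v(x))\equiv0\mod(x-\xi)^{e^2+1}.
\]
After clearing denominators, their coefficients are polynomials in $v$ of degree $O(e^2)$.
If $v$ comes from $E$, the solutions are exactly the scalar multiples of the equation of $E$, by B\'ezout's theorem.
Take general linear combinations of the conditions, one fewer than the number of unknowns, and apply Cramer's rule.
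We obtain a polynomial $g_v(x,y)$ of degree at most $e$ whose coefficients are polynomials in $v$ of degree $O(e^4)$. For each of our finitely many $E$, it is an equation of $E$ at the corresponding $v$.

\emph{Step 2: stratification.}
Let $b(x,y)$ be the reduced equation of the branch curve, and $\Delta_v(x)$ the discriminant of $bg_v$ with respect to $y$.
Partition $\CC^{k+1}$ according to whether $y^e$ occurs in $g_v$, the degree of $\Delta_v$, and the number of its distinct roots.
Using subresultants, these data are determined by the vanishing or non-vanishing of $e^{O(1)}$ polynomials in $v$ of degree $e^{O(1)}$.
The sign conditions on $s$ real polynomials of degree at most $D$ in $n$ variables have $(sD)^{O(n)}$ connected components in total \cite{PR}.
Hence our partition has $e^{O(1)}$ connected pieces.

Let $\Sigma$ be a piece containing the point $v$ of some $E$.
On $\Sigma$, the monomial $y^e$ occurs in $g_v$, and the distinct roots of $\Delta_v\neq0$ move continuously without colliding.
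Over the complement of these roots in the $x$-line, the curve $\{g_v=0\}$ and its preimage in $X$ are unramified coverings of constant topological type.
So for every $v\in\Sigma$, the curve $\{g_v=0\}$ is integral and its preimage has a rational component.
Since $X$ has only countably many rational curves and $\Sigma$ is connected, $\{g_v=0\}$ is independent of $v\in\Sigma$.
Thus each piece accounts for at most one $E$, which proves the polynomial bound.
The last assertion now follows from Theorem \ref{thm} (i).
\qed

\medskip

For the second part we need Demailly's existence theorem for jet differentials, in its twisted form.
Given a subbundle $V$ of a tangent bundle, $E^{\rm GG}_{k,m}V^*$ denotes the sheaf of polynomials of weighted degree $m$ in the first $k$ derivatives of parametrized curves tangent to $V$.

\begin{Fact}[{\cite[\S2]{Demailly}}]\label{fact:Dem}
Let $Z$ be a complex projective manifold, $V\subset T_Z$ a subbundle, and $F$ a $\QQ$-line bundle such that $\det V^*\otimes F$ is ample.
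Then $H^0(Z,E^{\rm GG}_{k,m}V^*\otimes F')\neq0$ for some $k,m\geq1$ and some line bundle $F'$ which is a positive multiple of $F$.
\end{Fact}

\subsection*{Proof of Theorem \ref{thm3} (ii)}
By (i), it is enough to find one differential equation for almost all the curves in question.
Let $\pi:Z\to X$ be the bundle of lines in $T_X$. Let $V\subset T_Z$ consist of the vectors which project into the tautological line $\cO(-1)\subset\pi^*T_X$.
Then $V$ is an extension of $\cO(-1)$ by $T_{Z/X}\cong\cO(2)$, where we use $K_X=0$. Hence $\det V^*=\cO(-1)$.
Choose $a\in\NN$ such that $A=\cO(1)+a\pi^*H$ is ample, and a rational number $0<\varepsilon\leq\eta/a$.
Fact \ref{fact:Dem} applies to $F=\cO(1)+\varepsilon A$ and gives a non-zero jet differential $P$.

The normalization of a rational curve $C$ lifts to a map $f:\PP^1\to Z$ tangent to $V$.
One has $\deg f^*\cO(-1)=2+r$, where $r$ is the degree of the ramification divisor of $\PP^1\to X$.
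If $C$ has at least $\eta\deg(C)$ singular branches, then $r\geq\eta\deg(C)$, so
\[
\deg f^*F\leq-2-r+\varepsilon a\deg(C)<0.
\]
Let $\psi(z)$ be any non-constant polynomial. Evaluating $P$ on the derivatives of $f\circ\psi$ gives a section of $(f\circ\psi)^*F'$.
It is regular on all of $\PP^1$, because the vector field $d/dz$ is. Having negative degree, it vanishes.

On a dense open set, a $k$-jet tangent to $V$ is described by a point of $X$, the values $y_1,\hdots,y_{k+1}$, and the derivatives $x',\hdots,x^{(k)}$ with respect to the parameter.
Thus $P$ becomes a non-zero polynomial in $x',\hdots,x^{(k)}$ with coefficients in $\CC(X)[y_1,\hdots,y_{k+1}]$.
By varying $\psi$, we can give $x',\hdots,x^{(k)}$ arbitrary values over a general point of $C$.
So every coefficient vanishes on $C$, unless $C$ is one of the finitely many curves outside our coordinate chart. Any non-zero coefficient is the required equation.
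\qed

\section{K3 surfaces with many rational curves}

We can now show that multiplicities contribute fully to the growth rate $\tau$.

\begin{prop}\label{prop:weights}
Let $\cC$ be a finite set of rational curves on $X$. Let $W_d$ be the sum of $\mu(\gamma)$ over all reduced paths $\gamma$ in $\cG(\cC)$ of degree at most $d$. Then
\[
\tau\geq\limsup_{d\to\infty}\frac{\log W_d}d.
\]
\end{prop}

\begin{proof}
We may assume that $\cC\supset\cD$. Join each vertex to $x_0$ by a fixed path.
This turns reduced paths into elements of $\pi_1(\cG(\cC),x_0)$, injectively for given endpoints. It changes $\deg$ and $\log\mu$ by bounded amounts.
So we may restrict the sum $W_d$ to such loops $\gamma$.

Choose two rational curves $K_1,K_2\notin\cC$ of degree greater than $d_0$, and apply Proposition \ref{prop:lift} to $\cC\cup\{K_1,K_2\}$.
Let $B$ be the constant of Fact \ref{fact:mult} (b) for the resulting $c$.
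Let $w$ run through the $2^{\lceil\sqrt d\rceil}$ products of $\lceil\sqrt d\rceil$ factors $\ell_{K_1}$ or $\ell_{K_2}$, and $\gamma$ through the loops counted by $W_d$.
The elements $w\gamma$ are pairwise distinct, and only a bounded number of edges of $\gamma$ cancel in $w\gamma$.
Hence there are a constant $c'$ and a bound $d'=d+O(\sqrt d)$ such that the curves in $\cL(w\gamma)$ have degree at most $d'$ and total multiplicity at least $\mu(\gamma)/c'$.

Fix $\eta>0$. Call a rational curve $\Gamma$ exceptional if it has at least $\eta\deg(\Gamma)$ singular branches.
By Theorem \ref{thm3} (ii), only polynomially many exceptional curves have degree at most $d'$, and each lies in at most two sets $\cL(w\gamma)$.
For $d\gg0$, we can therefore pick $w$ such that, for all $\gamma$ at once, $\cL(w\gamma)$ contains no exceptional curve.
All curves in these sets then have multiplicity at most $B^{\eta d'}$. Summing over $\gamma$ gives
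\[
S_{d'}\geq\frac{W_d}{2c'B^{\eta d'}}.
\]
Thus $\tau\geq\limsup\,(\log W_d)/d-\eta\log B$. Since $B$ does not depend on $\eta$, the claim follows.
\end{proof}

A single curve might carry most of the number $n_g$. In that case we will chain it to itself, using the next lemma. Its proof is the usual one for cuspidal plane curves.

\begin{lemm}\label{lem:cusp}
A rational curve $C\subset X$ with $p_a(C)>2346$ has two branches through the same point.
\end{lemm}

\begin{proof}
Assume that $C$ has only unibranch singularities, $s$ in number.
Let $\tilde X\to X$ be the minimal sequence of blow-ups making the reduced total transform $D$ of $C$ a simple normal crossing divisor.
Let $m_1,\hdots,m_n$ be the multiplicities of the strict transforms of $C$ at the centres, and let $s'$ be the number of centres lying on two exceptional curves. Each singular point gives at least one such centre, so $s'\geq s$.

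Write $K=K_{\tilde X}$. We have $K^2=-n$, the strict transform of $C$ has $K$-degree $\sum m_i$, and the exceptional curves have total $K$-degree $s'-s$.
As $D$ is a tree of smooth rational curves, $D.(K+D)=-2$. Thus
\[
(K+D)^2=\sum_i(m_i-1)+s'-s-2\geq\sum_i(m_i-1)-2.
\]
Since $K+D$ is effective, the logarithmic Miyaoka--Yau inequality \cite[Thm.~1.1]{Miyaoka84} gives
$(K+D)^2\leq3e(X\setminus C)=66$.
So $\sum(m_i-1)\leq68$, and $p_a(C)=\sum m_i(m_i-1)/2\leq69\cdot34=2346$.
\end{proof}

\subsection*{Proof of Theorem \ref{thm2}}
We apply Proposition \ref{prop:weights} to $\cC=\cR_L$, whose multiplicities add up to $n_g$ by Fact \ref{fact:mult} (a). Put $q=3L^2+24$.

Suppose first that $\mu(C)\leq n_g/2q$ for all $C\in\cR_L$.
By Lemma \ref{lem:pencil}, a reduced path ending at a curve can be continued to a set of next curves of total multiplicity at least $n_g/2$.
Hence $W_{k(L.H)}\geq(n_g/2)^{k-1}$ for all $k$.

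Otherwise $\mu(C)>n_g/2q$ for some $C\in\cR_L$. As $g\geq2347$, Lemma \ref{lem:cusp} gives a reduced loop which consists of two branches of $C$ through one point.
Its powers show that $W_{k(L.H)}\geq(n_g/2q)^k$ for all $k$.

In both cases, $\tau\geq\log(n_g/2q)/(L.H)$.
\qed

\subsection*{Proof of Theorem \ref{thm} (iii)}
If $\Pic(X)=\ZZ H$, then all members of $|H|$ are integral. For $h\geq2346$, Theorem \ref{thm2} and \eqref{eq:ng} give
\[
\tau\geq\frac1{2h}\log\frac{n_{h+1}}{12h+48}=\frac{2\pi}{\sqrt h}-\frac{31\log h}{8h}+O\Big(\frac1h\Big),
\]
with an absolute implied constant. This proves the lower bound for $h\geq h_0$. The upper bound is part (ii).
\qed

\begin{thebibliography}{99}

\bibitem{Artin} M.~Artin, \emph{Supersingular K3 surfaces}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{7} (1974).

\bibitem{Baltes} J.~Baltes, \emph{Singular rational curves on elliptic K3 surfaces}, Math. Nachr. (2023).

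\bibitem{BHPV} W.~Barth, K.~Hulek, C.~Peters, A.~Van de Ven, \emph{Compact complex surfaces}, 2nd ed., Springer, 2004.

\bibitem{Beauville} A.~Beauville, \emph{Counting rational curves on K3 surfaces}, Duke Math. J. \textbf{97} (1999).

\bibitem{BHT} F.~Bogomolov, B.~Hassett, Y.~Tschinkel, \emph{Constructing rational curves on K3 surfaces}, Duke Math. J. \textbf{157} (2011).

\bibitem{BT} F.~Bogomolov, Y.~Tschinkel, \emph{Density of rational points on elliptic K3 surfaces}, Asian J. Math. \textbf{4} (2000).

\bibitem{BL} J.~Bryan, N.~C.~Leung, \emph{The enumerative geometry of K3 surfaces and modular forms}, J. Amer. Math. Soc. \textbf{13} (2000).

\bibitem{Chen} X.~Chen, \emph{Rational curves on K3 surfaces}, J. Algebraic Geom. \textbf{8} (1999).

\bibitem{CG} X.~Chen, F.~Gounelas, \emph{Curves of maximal moduli on K3 surfaces}, Forum Math. Sigma \textbf{10} (2022).

\bibitem{CGL} X.~Chen, F.~Gounelas, C.~Liedtke, \emph{Curves on K3 surfaces}, Duke Math. J. \textbf{171} (2022).

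\bibitem{Deligne} P.~Deligne, \emph{Rel\`evement des surfaces K3 en caract\'eristique nulle}, in: Surfaces alg\'ebriques, Lecture Notes in Math. \textbf{868}, Springer, 1981.

\bibitem{Demailly} J.-P.~Demailly, \emph{Holomorphic Morse inequalities and the Green--Griffiths--Lang conjecture}, Pure Appl. Math. Q. \textbf{7} (2011).

\bibitem{FGS} B.~Fantechi, L.~G\"ottsche, D.~van Straten, \emph{Euler number of the compactified Jacobian and multiplicity of rational curves}, J. Algebraic Geom. \textbf{8} (1999).

\bibitem{IIL} K.~Ito, T.~Ito, C.~Liedtke, \emph{Deformations of rational curves in positive characteristic}, J. Reine Angew. Math. \textbf{769} (2020).

\bibitem{LL} J.~Li, C.~Liedtke, \emph{Rational curves on K3 surfaces}, Invent. Math. \textbf{188} (2012).

\bibitem{Miyaoka84} Y.~Miyaoka, \emph{The maximal number of quotient singularities on surfaces with given numerical invariants}, Math. Ann. \textbf{268} (1984).

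\bibitem{Miyaoka} Y.~Miyaoka, \emph{Counting lines and conics on a surface}, Publ. Res. Inst. Math. Sci. \textbf{45} (2009).

\bibitem{MM} S.~Mori, S.~Mukai, \emph{The uniruledness of the moduli space of curves of genus 11}, in: Algebraic geometry, Lecture Notes in Math. \textbf{1016}, Springer, 1983.

\bibitem{PR} R.~Pollack, M.-F.~Roy, \emph{On the number of cells defined by a set of polynomials}, C. R. Acad. Sci. Paris \textbf{316} (1993).

\bibitem{RS} S.~Rams, M.~Sch\"utt, \emph{24 rational curves on K3 surfaces}, arXiv:1907.04182.

\bibitem{SSTT} A.~N.~Shankar, A.~Shankar, Y.~Tang, S.~Tayou, \emph{Exceptional jumps of Picard ranks of reductions of K3 surfaces over number fields}, Forum Math. Pi \textbf{10} (2022).

\bibitem{Shioda} T.~Shioda, \emph{An example of unirational surfaces in characteristic $p$}, Math. Ann. \textbf{211} (1974).

\bibitem{Tayou} S.~Tayou, \emph{Picard rank jumps for K3 surfaces with bad reduction}, arXiv:2203.09559.

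\bibitem{YZ} S.-T.~Yau, E.~Zaslow, \emph{BPS states, string duality, and nodal curves on K3}, Nuclear Phys. B \textbf{471} (1996).

\end{thebibliography}

\end{document}
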